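\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\boL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remarq}{Remark}

\title{Short geodesics and taut foliations in hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Calegari asked whether there is a universal $\eps>0$ such that, for any taut foliation of a hyperbolic $3$-manifold, a closed geodesic of length less than $\eps$ is isotopic into a leaf or to a transversal. We show that the answer is no, already for fibrations over the circle. For general taut foliations it is still no when isotopy is replaced by homotopy. For a fibration of genus $g$ of a closed manifold $M$, we prove that the alternative does hold below the length $c/\min(g,\vol M)$, and that this order of magnitude is optimal. The proof rests on the behaviour of embedded minimal surfaces near a short geodesic.
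\end{abstract}

\maketitle

\section{Introduction}

A short closed geodesic $\gamma$ in a hyperbolic $3$-manifold $M$ is the core of a wide solid torus. In particular it is a knot, and one would like to know how this knot sits with respect to the surfaces of $M$. Otal~\cite{Ota} proved that, if $M$ fibers over the circle, $\gamma$ is isotopic into a fiber as soon as its length is below a constant that depends on the genus. Breslin~\cite{Bre} obtained the same conclusion for strongly irreducible Heegaard surfaces, again with a constant that depends on the genus.

Without a bound on the genus, a short geodesic can also be transverse to the fibers. In his problem list, Calegari asked whether these are the only two possibilities \cite[Question~10.5]{Cal}. Is there a universal $\eps>0$ such that, for every taut foliation of a hyperbolic $3$-manifold, every geodesic of length less than $\eps$ is isotopic either into a leaf or to a transversal? As he observes, the homotopy form of this question asks whether taut foliations can branch at arbitrarily small scales. Our first result answers both forms.

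\begin{thmA}
There is a constant $C$ such that, for every even $n\ge 6$, the following examples exist. In both, $M$ is a closed hyperbolic $3$-manifold of volume at most $Cn$ and $\gamma$ is a primitive closed geodesic of length at most $C/n$.
\begin{enumerate}
\item $M$ fibers over the circle with fiber of genus $2n$, and $\gamma$ is isotopic neither into a fiber nor to a transversal.
\item $M$ has a smooth taut foliation, and $\gamma$ is homologous neither to a loop in a leaf nor to a closed transversal.
\end{enumerate}
\end{thmA}

In the first example $\gamma$ is homotopic to a non simple curve of the fiber. So Otal's constant has to depend on the genus even for manifolds homeomorphic to $S\times\R$.

The problem is then to find the length at which the alternative starts to hold. Most of the paper is devoted to the following result, which is optimal up to the value of $c$ by Theorem~A.

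\begin{thmB}
There is a universal $c>0$ such that the following holds. Let $M$ be a closed orientable hyperbolic $3$-manifold that fibers over the circle with connected fiber of genus $g$. Let $\gamma$ be a primitive closed geodesic of length
$$
\ell\le \frac{c}{\min(g,\vol M)}.
$$
Then $\gamma$ is isotopic into a fiber or to a curve transverse to the fibration.
\end{thmB}

We also obtain an optimal statement for the compact leaves of any taut foliation (Corollary~\ref{cor:taut}).

Minimal surfaces near a short geodesic were studied by Hass~\cite{Has}, by Huang and Wang~\cite{HuWa} and by Mazet and Rosenberg~\cite{MaRo}. Our starting point is the idea behind the transversality result of \cite[Section~3]{MaRo}. An embedded minimal surface of bounded curvature cannot cross its images under the loxodromic transformation, so near the geodesic it is a stack of ordered graphs. Mazet and Rosenberg deduce that, when the boundary of the tube has bounded diameter, the surface avoids the deep part of the tube or crosses it along meridian disks of large area. The tube may have radius only about $\frac12\log(1/\ell)$, so the area obtained is of order $\ell^{-1/2}$. This gives information when $\ell$ is at most of order $g^{-2}$. We know of no earlier result beyond this range, or with a threshold that depends only on the volume.

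To reach the order $g^{-1}$, we follow the stack after it leaves the tube. Near $\gamma$, two consecutive sheets are at distance $O(\ell)$, and their distance essentially satisfies $\Delta u\le 2u$. We show that they stay close over an area of order $1/\ell$, unless the region where they are close carries a non abelian group (Proposition~\ref{prop:area}). In the latter case this region lies in an essential product, and the position of $\gamma$ can be read from the topology.

The main difficulty is that the least area fiber may stay away from $\gamma$. We then use min-max theory, as Breslin does, to bring a minimal fiber of index at most $1$ close to $\gamma$. Such a fiber has no uniform curvature bound, so the area estimate has to allow a small exceptional set.

For foliations without compact leaves we prove no positive result. It would be interesting to know whether the threshold $c/\vol M$ works for all taut foliations.

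Section~\ref{sec:tube} contains the facts we need about tubes, and two topological lemmas. In Section~\ref{sec:sheets} we prove the area estimate for parallel sheets. Section~\ref{sec:stable} deals with stable surfaces and Section~\ref{sec:index} completes the proof of Theorem~B. Theorem~A is the combination of Propositions~\ref{prop:ex1} and~\ref{prop:ex2} in Section~\ref{sec:ex}, which can be read independently. Appendix~\ref{sec:app} contains an estimate for surfaces of index $1$.

\subsection*{Preliminary remarks}
The manifold $M$ is closed, connected and oriented. Unless otherwise stated, surfaces in $M$ are closed, embedded and oriented, and $|\Sigma|$ is the area of $\Sigma$. Incompressible means $\pi_1$-injective without sphere components. Any surface isotopic to a fiber is called a fiber. An incompressible surface is \emph{norm minimizing} if it realizes the Thurston norm of its homology class. Fibers, and finite unions of compact leaves of a cooriented taut foliation, are norm minimizing~\cite{Thu2}.

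A connected subset of $\Sigma$ is \emph{cyclic} if the image of its fundamental group in that of $\Sigma$ is trivial or cyclic. We write
$$
\mu(\Sigma)=\min(|\chi(\Sigma)|,\vol M).
$$
For incompressible $\Sigma$, this number has a universal positive lower bound.

The letters $c$ and $C$ denote positive universal constants that may change from line to line. A subscript indicates dependence on a parameter.

\section{Surfaces in tubular neighborhoods}\label{sec:tube}

In this section we fix the notation and prove two lemmas that involve no minimal surface.

\subsection{The tube around a short geodesic}
Let $\gamma$ be a primitive closed geodesic of small length $\ell$. Let $N_r$ be its closed $r$-neighborhood and $S_r=\partial N_r$. By Meyerhoff~\cite{Mey}, $N_r$ is an embedded solid torus for $r<R_\ell$, where $R_\ell\to\infty$ as $\ell\to0$. We have
$$
\vol N_r=\pi\ell\sinh^2r,\qquad |S_r|=\pi\ell\sinh 2r.
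$$
We only use radii that are bounded independently of $\ell$, and we always take $\ell$ small enough for them to be less than $R_\ell$. We also recall from~\cite{Mey} that $1/10$ is a Margulis number.

We say that a surface $\Sigma$ is \emph{inessential in $N_r$} if every loop in $\Sigma\cap N_r$ is null homotopic in $M$.

\begin{lem}\label{lem:level}
Let $\Sigma$ be incompressible and $r<R_\ell$.
\begin{enumerate}
\item Assume that $\Sigma$ is transverse to $S_r$ and that all the curves of $\Sigma\cap S_r$ are null homotopic in $M$. Then each component of $\Sigma\cap N_r$ lies in a disk of $\Sigma$ bounded by one of these curves.
\item If $\Sigma$ is a fiber and $\gamma$ is not isotopic into a fiber, then $\Sigma$ is inessential in $N_r$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), each curve bounds a disk in $\Sigma$. A component of $\Sigma\cap N_r$ contained in none of these disks would carry the fundamental group of a component of $\Sigma$. This is impossible since $\pi_1N_r=\Z$.

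For (2), increase $r$ slightly so that $\Sigma$ is transverse to $S_r$. Assume that a curve $\sigma$ of $\Sigma\cap S_r$ represents $\gamma^k$ with $k\neq0$. Then $\gamma$ belongs to the fiber subgroup. An essential simple curve of an orientable surface is not a proper power, so $k=\pm1$. Thus $\sigma$ is a longitude of $N_r$ and is isotopic to $\gamma$, which is excluded. So (1) applies.
\end{proof}

\subsection{An orientation property}

\begin{lem}\label{lem:orient}
Let $Q$ be a connected surface, not necessarily closed, and let $i,j:Q\to\Sigma$ be homotopic embeddings in a closed oriented surface of genus at least $2$. If $i(Q)$ is not cyclic, then $i$ and $j$ induce the same orientation on $Q$.
\end{lem}

\begin{proof}
We can assume that $Q$ is compact. If a boundary curve has null homotopic images, these bound disks that do not contain $i(Q)$ and $j(Q)$ respectively. We cap off all such curves and extend $i$ and $j$. They remain homotopic because $\pi_2\Sigma=0$. Now both maps are $\pi_1$-injective and $\chi(Q)<0$, so we can replace $Q$ by an essential pair of pants.

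Lift $i$, $j$ and the homotopy to the cover associated with $i_*\pi_1Q$, which is an open pair of pants.  Both lifts are embeddings and homotopy equivalences, so each boundary curve cuts off an end. The orientation is preserved exactly when the oriented boundary curves go to positive loops around the ends. No positive loop is homotopic to the inverse of a positive loop, so this depends only on the homotopy class.
\end{proof}

\section{Parallel sheets}\label{sec:sheets}

Throughout this section, $\Sigma$ is an incompressible minimal surface which is either stable, or connected of index $1$.

In Section~\ref{sec:index} we need a generic metric. So we allow $M$ to carry any metric that is close enough to the hyperbolic one in the $C^\infty$ topology; $\gamma$, $\ell$ and $N_r$ still refer to the hyperbolic metric. In particular we ask that the sectional curvatures lie in $[-1-\eta,-1+\eta]$, with $100\eta|\chi(\Sigma)|\le1$. By the Gauss equation, $\Sigma$ has curvature $K\le-1+\eta$ and
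\begin{equation}\label{eq:gauss}
|\Sigma|\le 7|\chi(\Sigma)|,\qquad \eta|\Sigma|\le 1/10.
\end{equation}

\subsection{The gap function}

The following lemma is proved in Appendix~\ref{sec:app}.

\begin{lem}\label{lem:good}
There is a compact subsurface $\Sigma_0\subset\Sigma$, with piecewise smooth boundary of length at most $2$, such that $|\Sigma\setminus\Sigma_0|\le1$ and $|A|\le C$ at all points within intrinsic distance $1/200$ of $\Sigma_0$. If $\Sigma$ is stable, we can take $\Sigma_0=\Sigma$.
\end{lem}

Let $\widetilde\Sigma$ and $\widetilde\Sigma_0$ be the full preimages in the universal cover. The next lemma is the form in which we use the idea of \cite{MaRo}.

\begin{lem}\label{lem:sheets}
There are universal $\delta_0,\eps_0>0$ with the following property. Let $x,y\in\widetilde\Sigma_0$ be at distance at most $10\eps_0$. Then the normal lines at $x$ and $y$ make an angle at most $10^{-3}$. Moreover a neighborhood of $y$ in $\widetilde\Sigma$ is the normal graph of a function $u$ over the intrinsic disk of center $x$ and radius $\delta_0$. Either $u\equiv0$ or $u$ has no zero, and if $u>0$ then
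\begin{equation}\label{eq:u}
|\nabla u|\le Cu,\qquad \Delta u\le(2+2\eta)u+Cu^2.
\end{equation}
\end{lem}

\begin{proof}
By the curvature bound, $\widetilde\Sigma$ is, near $x$ and near $y$, a graph of uniform size over its tangent plane. If the angle between the two planes were at least $10^{-3}$ and $\eps_0$ were small enough, these graphs would cross. Hence the second one is a normal graph with small $C^1$ norm over a disk of uniform radius $2\delta_0$ in the first one. Since $\widetilde\Sigma$ is embedded, the zero set of $u$ is open and closed.

Both $0$ and $u$ solve the equation of minimal normal graphs, so $u$ solves a linear elliptic equation with uniformly controlled coefficients. If $u>0$, the Harnack inequality and the Schauder estimates give $|\nabla u|+|\nabla^2u|\le Cu$ on the disk of radius $\delta_0$. The equation then reads
$$
\Delta u+(|A|^2+\Ric(\nu,\nu))u=O(u^2),
$$
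and $\Ric\ge-2-2\eta$.
\end{proof}

We call these disks \emph{sheets}. To pass from one sheet to the next, we use a smooth line field $\boL$ on the $2\eps_0$-neighborhood of $\Sigma_0$ such that
\begin{itemize}
\item[L1] in the universal cover, $\boL(w)$ makes an angle at most $1/10$ with the normal line at every point of $\widetilde\Sigma_0$ within $2\eps_0$ of $w$;
\item[L2] $|\nabla\boL|\le C$.
\end{itemize}
Such a field exists, even with $1/100$ in L1. Indeed, transport $\nu\otimes\nu$ to $w$ from a nearest point of $\widetilde\Sigma_0$, chosen measurably and equivariantly. Average over balls of radius $\eps_0$ with a smooth kernel, and take the eigenline of the largest eigenvalue. Only L1 and L2 are used below. They imply that the flow along $\boL$ has bounded distortion for times up to $\eps_0$.

Let $X=\Sigma_0\times\{+,-\}$ be the set of points of $\Sigma_0$ together with a side. From $x\in X$, follow $\boL$ on the given side. If this curve meets $\Sigma_0$ again after a length less than $\eps_0$, let $x^*\in X$ be the first such point, together with the side of arrival. The curve from $x$ to $x^*$ is the \emph{arc} of $x$. The map $x\mapsto x^*$ is an involution of its domain, and it is piecewise $C$-Lipschitz.

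Let $Z$ be the set of $x\in X$ such that $x$ or $x^*$ lies on $\partial\Sigma_0$. Its length is at most $C$. Let $G$ be the set of $x\in X\setminus Z$ for which $x^*$ is defined. Then $G$ is open and $x\mapsto x^*$ is a diffeomorphism of $G$.

For $x\in G$, let $u(x)>0$ be the height above $x$ of the sheet through $x^*$. This \emph{gap function} is smooth on $G$ and satisfies~\eqref{eq:u}. It is comparable to the length of the arc. Each point of $M$ is interior to the arcs of at most two points of $G$, so
\begin{equation}\label{eq:vol}
\int_Gu\le C\vol M.
\end{equation}
Finally, a limit of arcs of length at most $\eps_0/2$ meets $\Sigma_0$ again. So there is a universal $\eps_1>0$ such that
\begin{equation}\label{eq:closed}
\text{the closure of }\{x\in G\mid u(x)\le\eps_1\}\text{ is contained in }G\cup Z.
\end{equation}

\subsection{The area estimate}

We now prove the main estimate of the paper. The argument is a symmetrization in the manner of Talenti~\cite{Tal}. For totally geodesic surfaces, the estimate is close to the collar lemma of Basmajian~\cite{Bas}.

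\begin{prop}\label{prop:area}
There are universal $a_0,c>0$ such that the following holds. Let $P$ be a union of cyclic components of $G$. If $u\le t_0$ on a subset of $P$ of area at least $a_0$, then $\mu(\Sigma)\ge c/t_0$.
\end{prop}

\begin{proof}
Let $h=u/(1+Cu/2)$, with $C$ as in~\eqref{eq:u}. Since $h$ is an increasing concave function of $u$, we have
$$
h\le u,\qquad |\nabla h|\le Ch,\qquad \Delta h\le(2+2\eta)h.
$$
Fix a universal $\eps_2>0$ such that $h\le\eps_2$ implies $u\le\eps_1$. As $\mu(\Sigma)$ is bounded below, we can assume $t_0\le\eps_2/2$.

For $t\le\eps_2$, let $P_t=P\cap\{h<t\}$. Let $a(t)$ be its area and $L(t)$ the length of $P\cap\{h=t\}$. By~\eqref{eq:closed}, the boundary of $P_t$ is contained in the union of this level set and $Z$.

Each component of $P$ lifts to a cover of $\Sigma$ with trivial or cyclic fundamental group. On the universal cover of $\Sigma$, consider a Busemann function centered at a fixed point of this group. Its gradient is invariant, so it defines on the component a unit vector field with divergence at least $1-\eta$. We apply the divergence theorem on $P_t$ to this field and to $\nabla h$. The set $Z$ contributes at most $C$ in the first case and $Ct$ in the second, and so do the terms in $\eta$, by~\eqref{eq:gauss}. Thus there is a universal $b$ such that, for almost every $t$,
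$$
a(t)\le L(t)+b,\qquad \int_{P\cap\{h=t\}}|\nabla h|\le 2\int_{P_t}h+bt.
$$
When $a(t)>b$, the coarea formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:aprime}
a'(t)\ge\frac{(a(t)-b)^2}{2\int_{P_t}h+bt}.
\end{equation}

Set $a_0=b+1$ and $s_1=a(\eps_2)-b\ge1$. Let $\tau$ be the nondecreasing rearrangement of $h$ on $P_{\eps_2}$, that is, the inverse function of $a$. For $1\le s\le s_1$, define
$$
m(s)=\int_0^{s+b}\tau.
$$
By~\eqref{eq:aprime}, $m'$ is Lipschitz, $m'(s_1)=\eps_2$ and $s^2m''\le2m+bm'$ almost everywhere. The hypothesis gives $m'(1)\le t_0$ and $m(1)\le a_0t_0$. The function $s^2m'-(2s+b)m$ is then nonincreasing, so
\begin{equation}\label{eq:wronsk}
s^2m'\le(2s+b)m+t_0.
\end{equation}
This implies $(e^{b/s}m/s^2)'\le e^bt_0s^{-4}$, hence $m\le Ct_0s^2$.

Now we evaluate~\eqref{eq:wronsk} at $s_1$. Using the bound on $m$, we get $\eps_2\le Ct_0s_1$. Using $t_0\le\eps_2/2$, we get $m(s_1)\ge cs_1$. So both $s_1$ and $m(s_1)$ are at least $c/t_0$. On the other hand, $s_1\le14|\chi(\Sigma)|$ by~\eqref{eq:gauss} and $m(s_1)\le C\vol M$ by~\eqref{eq:vol}.
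\end{proof}

\subsection{The gaps near a short geodesic}

Near $\gamma$, the hypothesis on $u$ holds with $t_0$ of order $\ell$.

\begin{lem}\label{lem:small}
There is a universal $\rho\ge2$ such that the following holds for any $r$, when $\ell$ is small in terms of $r$. Assume that $\Sigma$ is inessential in $N_{r+2\rho}$. Let $p\in\Sigma\cap N_r$, and let $B$ be the intrinsic ball of center $p$ and radius $\rho$, with a choice of side. Then $B\cap G$ contains a set of area at least $a_0$ on which $u\le C_r\ell$, and whose arcs lie in $N_{r+2\rho}$ and meet $\Sigma$ only at their ends.
\end{lem}

\begin{proof}
Since $B$ contains no essential loop and $K<0$, it is an embedded disk of area at least $\pi\rho^2$. From $x\in B\cap\Sigma_0$, follow $\boL$ until the first return to $\Sigma$, or for the length $\eps_0$ if this comes first. Let $\lambda(x)$ be the length obtained. These curves lie in $N_{r+2\rho}$ and cover each point at most twice. So
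$$
\int_{B\cap\Sigma_0}\lambda\le C\vol N_{r+2\rho}\le C_r\ell.
$$
Thus $\lambda\le C_r\ell<\eps_0$ outside a set of area $1$. The points whose curve ends in $\Sigma\setminus\Sigma_0$ are obtained from this set by flowing back, so their area is at most a universal $C$. It is enough to choose $\pi\rho^2\ge a_0+C+2$.
\end{proof}

\section{The stable case}\label{sec:stable}

In this section we describe the position of $\gamma$ when a stable norm minimizing surface comes near it. Close sheets of minimal surfaces were used to find product regions by Colding and Gabai~\cite{CoGa}. We fill the holes of these regions as Lackenby~\cite{Lac} does for normal surfaces.

\subsection{Transversality up to isotopy}

\begin{prop}\label{prop:stable}
For any $r\ge1$ there is $c_r>0$ such that the following holds. Let $\Sigma$ be a norm minimizing stable minimal surface that meets $N_r$ and is inessential in $N_{r+1+2\rho}$. Assume $\ell\le c_r/\mu(\Sigma)$. Then $\gamma$ is isotopic to a curve whose intersections with $\Sigma$ all have the same sign. If $\Sigma$ is a fiber, $\gamma$ is isotopic to a curve transverse to the fibration.
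\end{prop}

\begin{proof}
Here $\Sigma_0=\Sigma$ and $Z$ is empty. Let $x\in X$ lie in $N_{r+1}$. By Lemma~\ref{lem:small}, $u\le C_r\ell$ at some point of the intrinsic ball of center $x$ and radius $\rho$. By~\eqref{eq:u} and~\eqref{eq:closed}, the whole ball is contained in $G$, and $u\le C_r\ell$ on it. Let $Q_x$ be the component of $G$ containing $x$. If $c_r$ is small, Proposition~\ref{prop:area} shows that $Q_x$ is not cyclic.

The union of the arcs of all these points $x$ meets $N_r$ in a non empty set which is open and closed. So these arcs cover $N_r$.

We now adjust $\boL$. Suppose it makes an angle less than $1/100$ with $\gamma$ at some point. By L2, on a tube of universal radius it then makes an angle less than $1/50$ with the direction of translation along $\gamma$. Interpolating between the two, we get a field that satisfies L1 and L2 and is tangent to $\gamma$, and we start again with this field. So we can assume that either $\boL$ is tangent to $\gamma$, or it makes an angle at least $1/100$ with $\gamma$ everywhere.

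Let $W$ be the irreducible manifold obtained by cutting $M$ along $\Sigma$, so that $\partial W=X$. Choose a compact connected subsurface $Q\subset Q_x$ which is not cyclic, with $Q^*=Q$ if $Q_x^*=Q_x$. The arcs of the points of $Q$ form an interval bundle $E\subset W$ with horizontal boundary $Q\cup Q^*$.

Suppose that an annulus of the vertical boundary of $E$ has null homotopic ends. These ends bound two disks in $X$. Neither disk contains $Q$ or $Q^*$, so they are disjoint. Together with the annulus they bound a ball, which does not contain $E$. We add all such balls to $E$ and extend the bundle structure. The horizontal boundary $\partial_hE$ is now an essential subsurface of negative Euler characteristic.

The surfaces $Q$ and $Q^*$ lie on opposite sides of $\Sigma$. Otherwise, remove $\partial_hE$ from $\Sigma$ and add the vertical annuli. The resulting oriented surface is homologous to $\Sigma$, has no sphere component and has larger Euler characteristic. This contradicts the fact that $\Sigma$ is norm minimizing.

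By compactness, there are finitely many components $Q_x$. Taking the subsurfaces $Q$ large enough, we get a disjoint union of product bundles, still denoted by $E$, whose image in $M$ contains $N_r$. Each of its fibers goes from the positive side of $\Sigma$ to the negative side, and this orients $\boL$ on $N_r$. Let $F$ be a smooth function from the image of $E$ to $\R/\Z$ that vanishes on $\Sigma$ and increases from $0$ to $1$, with positive derivative, along each fiber of $E$.

If $\Sigma$ is a fiber, then $W\cong\Sigma\times[0,1]$. The annuli of $\partial E$ can be isotoped to vertical ones~\cite{Wal}, so the product structure of $E$ extends to $W$. We then take for $F$ the restriction of a fibration $M\to\R/\Z$ with fiber $\Sigma$. This fibration is isotopic to the given one~\cite{Thu2}.

It remains to isotope $\gamma$ inside $N_r$ to a curve along which $dF$ does not vanish. If $\boL$ is tangent to $\gamma$, there is nothing to do. In the other case, L2 and the bound on the angle give a universal $\delta>0$ such that the flow lines of $\boL$ of length $2\delta$ centered on $\gamma$ form an embedded annulus. On its universal cover we use the coordinates $(z,s)$, where $z$ is arclength on $\gamma$ and $|s|\le\delta$ is the flow time. A lift of $F$ satisfies
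$$
\partial_s\widetilde F>0,\qquad \widetilde F(z+\ell,s)=\widetilde F(z,s)+k,
$$
for some $k\in\Z$.

Some point $(0,s_0)$ with $|s_0|\le C_r\ell$ lies on a sheet of $\widetilde\Sigma$, on which $\widetilde F$ is an integer $j$. On the image of this sheet under the loxodromic transformation, $\widetilde F=j+k$. Both sheets cross every flow line with $0\le z\le\ell$ at a time $|s|\le C_r\ell<\delta$. So the equation
$$
\widetilde F(z,\sigma(z))=j+kz/\ell
$$
defines a smooth $\ell$-periodic function $\sigma$, whose graph is isotopic to $\gamma$. If $k=0$, this graph is an essential loop in $\Sigma\cap N_r$, which is excluded. So $k\neq0$ and the graph is the required curve.
\end{proof}

\begin{remarq}
The case where $\boL$ is tangent to $\gamma$ corresponds to the meridian disks of \cite{MaRo}. In the other case, the invariance of $\boL$ forces the twist angle of $\gamma$ to be $O(\ell)$. This is ruled out in \cite{MaRo} by the hypothesis on the diameter of the boundary of the tube, which we do not make.
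\end{remarq}

\subsection{Compact leaves}

\begin{cor}\label{cor:taut}
There is a universal $c>0$ such that the following holds. Let $\Sigma$ be a norm minimizing surface, for example a finite union of compact leaves of a cooriented taut foliation. If $\ell\le c/\mu(\Sigma)$, then $\gamma$ is homotopic to a curve whose intersections with $\Sigma$, if any, all have the same sign.
\end{cor}

\begin{proof}
Parallel components of $\Sigma$ have the same orientation, so we can keep one in each class. No component is null homologous. By Freedman, Hass and Scott~\cite{FHS} and by~\cite{Wal}, we can then assume that $\Sigma$ is a stable minimal surface.

If $\Sigma$ misses $N_1$, we are done. If $\Sigma$ is not inessential in $N_{2+2\rho}$, a nonzero power of $\gamma$ fixes a vertex of the tree dual to $\Sigma$. Then so does $\gamma$, which can therefore be homotoped off $\Sigma$. Otherwise Proposition~\ref{prop:stable} applies.
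\end{proof}

\section{The index one case}\label{sec:index}

In this section $M$ fibers over the circle. We endow it with a bumpy metric, that is, one for which no closed immersed minimal surface has a nonzero Jacobi field. By White~\cite{Whi}, we can take it as close to the hyperbolic metric as Section~\ref{sec:sheets} requires.

By~\cite{FHS}, there is an embedded least area fiber $\Sigma_*$. There are only finitely many stable minimal fibers, since their areas and curvatures are bounded and the metric is bumpy.

\subsection{A minimal fiber near the geodesic}

We use min-max theory through the following statement.

\begin{thm}[Ketover, Liokumovich and Song \cite{KLS}, Ketover \cite{Ket}]\label{th:minmax}
Let $S$ be a closed orientable surface of genus at least $2$. Endow $S\times[0,1]$ with a bumpy metric of negative curvature for which both boundary components are stable minimal surfaces. Then its interior contains an embedded minimal surface of index at most $1$ isotopic to $S\times\{1/2\}$.
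\end{thm}

This is the local min-max theorem of \cite{KLS} for the Heegaard surface $S\times\{1/2\}$. That theorem gives disjoint embedded minimal surfaces of total index at most $1$, one of which lies in the interior. By~\cite{Ket}, they are obtained, with their multiplicities, from the Heegaard surface by surgeries. Here this surface is incompressible, and there is no minimal sphere and no one-sided surface. So the limit is a single copy of it.

The next proof uses a disk exchange similar to that of Hass~\cite{Has}. Stable fibers on the two sides of a short geodesic also appear in the work of Farre and Vargas Pallete~\cite{FaVP}.

\begin{prop}\label{prop:near}
Assume that $\ell$ is less than a universal constant, that $\gamma$ is not isotopic into a fiber and that $\Sigma_*\cap N_3=\emptyset$. Then there is a minimal fiber of index at most $1$ that is disjoint from $\Sigma_*$ and meets $N_3$.
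\end{prop}

\begin{proof}
Cut $M$ along $\Sigma_*$. In the resulting product, consider the regions that are bounded by two disjoint stable minimal fibers and contain $N_3$ in their interior. Choose one that is minimal for inclusion, with boundary $\Sigma_-\cup\Sigma_+$. Theorem~\ref{th:minmax} gives a minimal fiber $\Sigma$ of index at most $1$ in its interior.

If $\Sigma$ meets $N_3$, we are done. Otherwise we can assume that $N_3$ lies between $\Sigma_-$ and $\Sigma$. By the choice of the region, $\Sigma$ is unstable. Push it slightly towards $\Sigma_-$ with its first eigenfunction, and let $\Omega$ be the region between the new surface and $\Sigma_-$, minus the interior of $N_{1/2}$. The new surface is a strictly mean convex boundary component of $\Omega$. We modify the metric inside $N_1$ so that $S_{1/2}$ is one too.

Since $\gamma$ is essential, $\Omega$ is irreducible. By~\cite{FHS}, there is an embedded surface $\Sigma'\subset\Omega$ that has least area among the maps homotopic in $\Omega$ to the pushed copy of $\Sigma$. This copy is not homologous to $\Sigma_-$ in $\Omega$. So, by the maximum principle, $\Sigma'$ lies in the interior, and it separates this copy from $\Sigma_-\cup S_{1/2}$.

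We claim that $\Sigma'$ misses $N_1$. Choose $r\in(5/2,3)$ such that $\Sigma'$ is transverse to $S_r$. Assume that a component of $\Sigma'\cap N_r$ meets $N_1$. By Lemma~\ref{lem:level}, it lies in a disk $D\subset\Sigma'$ with $\partial D\subset S_r$. Since $D$ misses $\gamma$, the curve $\partial D$ is not a meridian, so it bounds a disk in $S_r$. As $\pi_2\Omega=0$, exchanging the two disks does not change the homotopy class. Hence
$$
|D|\le|S_r|\le C\ell.
$$
On the other hand, $D$ contains a point of $S_{3/2}$. Lift $D$ to the universal cover of $M$. In the ball of radius $1/3$ around this point, the metric has not been modified and the lift has no boundary. The monotonicity formula gives $|D|\ge\pi/9$. This is a contradiction for $\ell$ small, and the claim is proved.

So $\Sigma'$ is a stable minimal fiber for the unmodified metric. If it missed $N_3$, it would bound with $\Sigma_-$ a smaller region containing $N_3$. Therefore it meets $N_3$.
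\end{proof}

\subsection{The proof of Theorem B}

Assume that $\gamma$ is not isotopic into a fiber. By Lemma~\ref{lem:level}, every fiber is inessential in all the tubes we consider. Set $r=3+2\rho$. If $\Sigma_*$ meets $N_r$, then Proposition~\ref{prop:stable} shows that $\gamma$ is isotopic to a transversal, provided the constant in Theorem~B is small enough.

Assume now that $\Sigma_*$ misses $N_r$, and let $\Sigma$ be given by Proposition~\ref{prop:near}. Apply Lemma~\ref{lem:small} at a point of $\Sigma\cap N_3$, on the positive side. We get a subset of $G$ of area at least $a_0$ on which $u\le C\ell$. Its arcs lie in $N_r$, so they miss $\Sigma_*$, and they meet $\Sigma$ only at their ends. Since $\Sigma$ separates $M\setminus\Sigma_*$, these arcs come back to the positive side of $\Sigma$. Moreover, in the infinite cyclic cover $\widehat M$, they join a lift $\widehat\Sigma$ of $\Sigma$ to itself.

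Let $Q$ be a component of $G$ that meets this subset. By connectedness, all the arcs of $Q$ come back to the positive side and lift to arcs from $\widehat\Sigma$ to itself. The first property says that the embedding $x\mapsto x^*$ of $Q$ in $\Sigma$ reverses the orientation. The second one says that it is homotopic in $\Sigma$ to the inclusion, because $\widehat\Sigma\subset\widehat M$ is a homotopy equivalence. By Lemma~\ref{lem:orient}, $Q$ is cyclic.

So Proposition~\ref{prop:area} applies to the union of these components. It shows that $\ell\min(2g-2,\vol M)$ is at least a universal positive constant. This is excluded when the constant in Theorem~B is small enough. \qed

\section{The examples}\label{sec:ex}

We now prove Theorem~A. By Section~\ref{sec:stable}, we should look for two oppositely oriented sheets that cross $\gamma$ and stay close only over a disk. We take them totally geodesic, so that $\gamma$ comes from the product of two reflections. This way of producing short geodesics goes back to Agol~\cite{Ago}.

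\subsection{A knotted geodesic in a surface bundle}

\begin{prop}\label{prop:ex1}
For every $n\ge4$, there is a closed hyperbolic $3$-manifold of volume at most $Cn$ that fibers with fiber $S$ of genus $2n$ and has the following property. It contains a primitive closed geodesic of length less than $15/n$ which is homotopic into $S$, but not to a simple curve of $S$.
\end{prop}

Such a geodesic is not isotopic into a fiber. It has degree $0$ over the circle, so it is not homotopic to a transversal either.

We start with the surface. On the round sphere, let $\alpha_1$ and $\alpha_2$ be two parallels; they bound two caps and a band. Take $n$ disjoint meridian segments going from one cap to the other, numbered in cyclic order. Let $\beta_1,\dots,\beta_n$ bound thin disjoint neighborhoods of them. Inside $\beta_i$, remove a small disk at each end of the segment, with boundary $x_i$ in the first cap and $y_i$ in the second. Remove one more disk, with boundary $z$, from the part of the band between $\beta_n$ and $\beta_1$. Let $S^+$ be the resulting planar surface and $S$ its double, which has genus $2n$.

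The curves $\alpha_1$ and $\alpha_2$ cut $S^+$ into the holed caps $U_1$, $U_2$ and a pair of pants $U_0$. The curves $\beta_i$, $x_i$ and $y_i$ bound a pair of pants $V_i$. Choose $2n$ disjoint arcs in $S^+$, joining $x_i$ to $y_i$, $x_i$ to $x_{i+1}$ for $i<n$, and $x_n$ to $z$. We take each of them to cross the union of the $\alpha_j$ and the $\beta_i$ twice. They cut $S^+$ into a disk. We define four multicurves in $S$:
$$
A_0=\alpha_1\cup\alpha_2\cup\partial S^+,\qquad A_1=A_3=\bigcup_i\beta_i,
$$
and $A_2$ is the union of the doubles of the $2n$ arcs. Finally, let
$$
Y=\big(S\times\R/4\Z\big)\setminus\bigcup_{k=0}^3A_k\times\{k\}.
$$

\begin{lem}
$Y$ has a complete hyperbolic metric of volume at most $Cn$.
\end{lem}

\begin{proof}
Realize all the curves as geodesics of $S$. The multicurves $A_0$ and $A_2$ fill $S$. The only curves that occur at two levels are the $\beta_i$, and each of them crosses both $A_0$ and $A_2$.

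The manifold $Y$ is irreducible since the removed curves are essential. The four levels split $\pi_1Y$ as a graph of groups whose vertex groups are copies of $\pi_1S$. A subgroup isomorphic to $\Z^2$ fixes no vertex of the Bass--Serre tree. So it preserves a line, and one of its elements $h\ne1$ fixes this line pointwise.

Consider the closed geodesic of $S$ associated with $h$. The subtree fixed by $h$ covers a component of the following graph. Its vertices are the four blocks $S\times(k,k+1)$. At level $k$, it has no edge if the geodesic crosses $A_k$, two edges if the geodesic is a component of $A_k$, and one edge otherwise. By the first paragraph, each component of this graph is a path with at most one double edge. So the line turns around a double edge, that is, around a removed curve. The subgroup is therefore peripheral.

Hence $Y$ is atoroidal. It is not Seifert fibered, so it is hyperbolic by Thurston's theorem~\cite{Thu1}. The curves have $O(n)$ crossings in $S$, so their exterior has a triangulation with $O(n)$ tetrahedra. This bounds the volume.
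\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ex1}]
By Mostow rigidity, we can assume that the symmetry $t\mapsto-t$ is an isometry of $Y$. Then $U_0$, $U_1$ and $U_2$, seen at level $0$, are totally geodesic. Push the interior of $V_i$ into the block $S\times(0,1)$, with $x_i$ and $y_i$ at level $0$ and $\beta_i$ at level $1$. We get $n$ disjoint essential thrice punctured spheres, disjoint from level $0$. By Adams~\cite{Ada}, they are isotopic to totally geodesic ones.

Fix a lift of the block $S\times(0,1)$ and identify its stabilizer with $\pi_1S$. The $n$ meridian segments cross $U_0$ along parallel arcs. So they have lifts to $\widetilde S$ that all start in the same lift $\widetilde U_1$, cross the same lift $\widetilde U_0$ and end in the same lift $\widetilde U_2$. Let $\widetilde V_i$ be the lift of $V_i$ that contains the $i$-th segment. In $\partial\Hy^3$, let $C_1$, $C_2$ and $D_i$ be the limit circles of $\widetilde U_1$, $\widetilde U_2$ and $\widetilde V_i$. No two of these circles cross.

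The circles $C_1$ and $C_2$ are disjoint. Otherwise the product of the reflections in $\widetilde U_1$ and $\widetilde U_2$ would be parabolic. The two planes would then enter the same cusp and have a nontrivial common stabilizer. This is impossible since, in $\widetilde S$, they are separated by two distinct boundary lines of $\widetilde U_0$. So we can assume that $C_1$ and $C_2$ are concentric, with radii $1$ and $e^d$, where $d>0$ is the distance between the two planes.

The stabilizer of $\widetilde V_i$ shares the parabolic element $x_i$ with that of $\widetilde U_1$, and the parabolic element $y_i$ with that of $\widetilde U_2$. So $D_i$ is tangent to both $C_1$ and $C_2$, at points that are distinct for distinct $i$. No $D_i$ surrounds $C_1$, since the others would cross it. Thus the $D_i$ bound $n$ equal disks with disjoint interiors in the annulus, and
$$
\tanh\frac d2\le\sin\frac\pi n.
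$$
For $n\ge4$, this gives $2d<15/n$.

Let $r_j$ be the reflection in $\widetilde U_j$. The element $r_1r_2=(r_1r_0)(r_0r_2)$ of $\pi_1Y$ has translation length $2d$. Its two factors are meridians of $\alpha_1$ and $\alpha_2$. The corresponding longitudes $a_1,a_2\in\pi_1S$ freely generate $\pi_1U_0$.

We now perform $1/N$ surgery on all the removed curves, with the framing given by the levels. This amounts to inserting powers of Dehn twists, so the result $M$ fibers with fiber $S\times\{1/2\}$. By Thurston's Dehn surgery theorem~\cite{Thu1}, for $N$ large, $M$ is hyperbolic, $\vol M\le\vol Y$ and the image $\gamma$ of $r_1r_2$ has translation length less than $15/n$. In $\pi_1M$ we have
$$
\gamma=a_1^{\pm N}a_2^{\pm N}\in\pi_1U_0.
$$
This element is not a proper power. For $N\ge2$ it is not peripheral in the pair of pants $U_0$, so it is not simple in $S$. Conjugation in $\pi_1M$ preserves the set of simple elements of $\pi_1S$, and the proposition follows.
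\end{proof}

\subsection{A foliation that branches at small scale}

The second example is built from L\"obell polyhedra, whose short geodesics were studied by Bogachev and Douba~\cite{BoDo}.

\begin{prop}\label{prop:ex2}
For every even $n\ge6$, there is a closed hyperbolic $3$-manifold of volume at most $Cn$ with a smooth cooriented taut foliation and a closed geodesic $\gamma$ of length at most $C/n$ such that the following holds. The foliation has two compact leaves $T_1$ and $T_2$, of Euler characteristic $4-n$, with
$$
\gamma\cdot T_1=1,\qquad\gamma\cdot T_2=-1.
$$
\end{prop}

The intersection numbers of a closed transversal with the compact leaves cannot take both signs, and those of a loop in a leaf vanish. So this proves part (2) of Theorem~A. It also shows that Corollary~\ref{cor:taut} is optimal.

\begin{proof}
The L\"obell polyhedron is the compact right-angled polyhedron whose faces are two $n$-gons and two rings of $n$ pentagons. Its $n$-gons are orthogonal to its axis of symmetry. Their distance $d$ satisfies $\cosh d=\cos(\pi/n)/\cos(2\pi/n)$ (see~\cite{BoDo}), so $d\le C/n$.

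Double this polyhedron along one $n$-gon. We get a right-angled polyhedron $\Pi$ with two $n$-gons $f_1$ and $f_2$ at distance $2d$, and three rings of $n$ faces. The rings adjacent to $f_1$ and to $f_2$ are disjoint.

Let $\Lambda$ be the reflection group of $\Pi$, and $\Lambda_j$ the subgroup generated by the ring adjacent to $f_j$. We color the faces with eight colors: two alternating colors for each ring, one for $f_1$ and one for $f_2$. This defines a morphism $\Lambda\to(\Z/2\Z)^8$. Adjacent faces have different colors, so its kernel $\Gamma$ is torsion free; it also preserves the orientation. The manifold $M=\Hy^3/\Gamma$ is made of $2^8$ copies of $\Pi$, so its volume is at most $Cn$.

The plane of $f_j$ projects to an embedded orientable totally geodesic surface $T_j$ with fundamental group $\Gamma\cap\Lambda_j$. It is made of four $n$-gons, so $\chi(T_j)=4-n$. The surfaces $T_1$ and $T_2$ are disjoint. The axis of $\Pi$ projects to a closed geodesic $\gamma$ of length $8d$. It crosses two copies of $f_1$, which differ by the color of $f_2$, so only one of them lies in $T_1$. The same holds for $T_2$. We orient the two surfaces so that $\gamma\cdot T_1=1$ and $\gamma\cdot T_2=-1$.

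Let us prove that $T_1\cup T_2$ is norm minimizing. Since the two rings are disjoint, killing all the other generators defines a retraction $\Lambda\to\Lambda_1*\Lambda_2$. It maps $\Gamma$ onto $\Gamma\cap(\Lambda_1*\Lambda_2)$. By the Kurosh theorem, this group has $\pi_1T_1*\pi_1T_2$ as a free factor. So there is a map from $M$ to the space obtained by joining $T_1$ and $T_2$ with a segment, whose restriction to each $T_j$ is homotopic to the inclusion.

Let $\Sigma$ be homologous to $T_1\cup T_2$. Make the restriction of the map to $\Sigma$ transverse to the midpoint of the segment, and perform surgery on $\Sigma$ along the preimage. This does not increase the Thurston complexity $\chi_-$. The resulting surface maps with total degree $1$ to each $T_j$. By Kneser's inequality for maps between surfaces,
$$
\chi_-(\Sigma)\ge|\chi(T_1)|+|\chi(T_2)|.
$$

Gabai~\cite[Theorem~5.5]{Gab} proved that, in a closed irreducible oriented $3$-manifold, a norm minimizing surface without torus components is a union of leaves of a smooth taut foliation, with matching coorientation. This gives the required foliation.
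\end{proof}

\appendix
\section{}\label{sec:app}

\subsection{Surfaces of index one}

We prove Lemma~\ref{lem:good}. We use Schoen's estimate in the form given in~\cite{RST}, which needs no bound on the injectivity radius. If an intrinsic ball of radius $s\le1$ in a two-sided minimal surface is stable, then $|A|\le C/s$ at its center. This settles the stable case.

Let $\Sigma$ be connected of index $1$, and let $q$ be a maximum point of $|A|$. Let $B_s$ be the intrinsic ball of center $q$ and radius $s$, and set $\delta=1/30$. If $B_{\delta/10}$ is stable, then $|A|\le C$ everywhere and we take $\Sigma_0=\Sigma$. Otherwise its complement is stable, so $|A|\le C$ outside $B_{\delta/5}$. It is then enough to prove
\begin{equation}\label{eq:ball}
|B_\delta|\le5\pi\delta^2.
\end{equation}
Indeed, the coarea formula and~\cite{Har} then give $s\in(\delta/2,\delta)$ such that $\partial B_s$ is piecewise smooth of length at most $2$, and we take $\Sigma_0=\Sigma\setminus B_s$.

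To prove~\eqref{eq:ball}, we combine the balancing argument of Hersch~\cite{Her} with the test function of Pogorelov~\cite{Pog}. The group $\pi_1B_\delta$ is generated by loops of length at most $2\delta<1/10$. By the Margulis lemma and incompressibility, $B_\delta$ is cyclic. So it has genus $0$, and there is a conformal embedding $\Phi$ of $B_\delta$ in the unit sphere of $\R^3$.

Let $\phi=\max(0,1-d_\Sigma(q,\cdot)/\delta)$. After composing $\Phi$ with a M\"obius transformation, the three functions $\phi\Phi_i$ are orthogonal to the first eigenfunction of the Jacobi operator. So their second variations are nonnegative. We add them and use $\int|\nabla\Phi|^2\le8\pi$ and $|A|^2+\Ric(\nu,\nu)\ge-2K-5$. This gives
$$
-2\int K\phi^2\le8\pi+(5+\delta^{-2})|B_\delta|.
$$

The length $L(s)$ of $\partial B_s$ satisfies $L'\le2\pi-\int_{B_s}K$ in the sense of distributions~\cite{Har}. Integrating against $\frac2\delta(1-\frac s\delta)$ on $[0,\delta]$, we obtain
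$$
-\int K\phi^2\ge2\delta^{-2}|B_\delta|-2\pi.
$$
Therefore $(3\delta^{-2}-5)|B_\delta|\le12\pi$, which implies~\eqref{eq:ball}. \qed

\end{document}
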